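\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\advance\hoffset-20mm \advance\textwidth40mm

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}

\begin{document}
\sloppy
\title[Solvable groups of birational transformations]
{On nilpotent and solvable groups \\ of birational transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

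\begin{abstract}
Let $X$ be an algebraic variety of dimension $n$ over a field of characteristic zero. It is proved that every solvable group of birational transformations of $X$ has a subgroup of finite index whose derived length is at most $2n$, and that this bound is sharp. If $X$ is rationally connected, then the index is bounded in terms of $n$. In particular, the theorem of Zassenhaus holds for the Cremona groups of all ranks: the derived length of their solvable subgroups is bounded by a function of the rank, and their locally solvable subgroups are solvable. For finitely generated nilpotent groups and for polycyclic groups the bound $2n$ is replaced by the sharp bounds $n$ and $n+1$.
\end{abstract}
\maketitle

\section*{Introduction}

Let $k$ be a field of characteristic zero and $K$ be the function field of a geometrically integral variety $X$ of dimension $n$ over $k$. The group $\Aut(K/k)$ is identified with the group $\Bir(X)$ of birational transformations of $X$. For $K=k(x_1,\ldots,x_n)$ it is the Cremona group $\Cr_n(k)$. The infinitesimal counterpart of $\Bir(X)$ is the Lie algebra of $k$-derivations of $K$. Makedonskyi and Petravchuk \cite{MP} showed that a Lie algebra of derivations of rank $n$ has derived length at most $n$ if it is nilpotent and at most $2n$ if it is solvable. For formal vector fields these bounds are due to Martelo and Rib\'on \cite{MR}, who needed them for solvable groups of local diffeomorphisms. It is natural to ask whether the dimension controls in the same way all solvable subgroups of $\Bir(X)$. For linear groups this is the content of the classical theorems of Zassenhaus and Mal'cev (see \cite{Weh}). The difficulty in the birational case is that an abstract subgroup of $\Bir(X)$ has no evident Lie algebra.

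Several cases are known. Solvable subgroups of $\Cr_2(\CC)$ have derived length at most $8$ by Urech \cite{Ur}, and Furter and Hed\'en \cite{FH} recently found the exact bound $5$. In any dimension, Regeta, Urech and van Santen \cite{RUS} obtained the bound $2n$ for connected solvable subgroups. Up to finite index, Abboud \cite{Ab} obtained the bound $n$ for finitely generated nilpotent groups of biregular automorphisms, and Golota \cite{Go} obtained the bound $2n$ for polycyclic subgroups of $\Bir(X)$. Finite subgroups are governed by the theorems of Prokhorov and Shramov \cite{PS1}, \cite{PS2} and Birkar \cite{Bi}. To our knowledge, no bound for arbitrary solvable subgroups of $\Cr_n(\CC)$ was known for $n\geq 3$, even up to finite index.

The main result of this paper is Theorem \ref{main}: \emph{every virtually solvable subgroup of $\Bir(X)$ has a normal subgroup of finite index and of derived length at most $2n$, and for rationally connected $X$ the index is bounded in terms of $n$ alone.} No finite generation, connectedness or regularity is assumed, and $2n$ cannot be lowered (Example \ref{sharp}). Consequently the solvable subgroups of $\Cr_n(k)$, and among them the solvable groups of polynomial automorphisms, have bounded derived length (Corollary \ref{zass}). We do not determine the exact value of this last bound. We also extend Abboud's theorem to birational actions (Theorem \ref{nilp}) and lower Golota's bound to the optimal value $n+1$ (Corollary \ref{polyc}).

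The proof reduces to groups that preserve no fibration. The central step (Proposition \ref{key}) shows that a commutative group of zero entropy and large rank always produces either a fibration or transformations of bounded degree. A large subgroup is turned into a commutative algebra of derivations by the $p$-adic method of \cite{Po}, \cite{CX}, \cite{Ab}. The leaves of these derivations on $X\times X$ have positive codimension, and we derive from this an invariant rational function on $X\times X$. Here we use the determinant method of Bombieri--Pila and Heath-Brown \cite{BP}, \cite{HB} and a zero estimate in the style of Masser and W\"ustholz \cite{MW}. (For a single map, invariants on powers of $X$ are studied in \cite{BMS}.) The argument requires polynomial bounds for degrees and heights. For the iterates of one map such bounds were recently proved by Hu \cite{Hu} and, for heights over number fields, by Hu and Song \cite{HS}. We need them for a whole group, with an exponent independent of its rank and of the field of definition, and we prove them in Section 2. As in the work of Xie \cite{Xie}, they come from recursive inequalities derived from Siu's inequality.

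Throughout the paper $K/k$ is a finitely generated extension of fields of characteristic zero, of transcendence degree $n\geq 1$, in which $k$ is algebraically closed, and $X$ is a smooth projective model of $K/k$. When only finitely many elements of $\Aut(K/k)$ are involved, we may descend to a ground field that is finitely generated over $\QQ$. The group of all automorphisms of $K$ that map $k$ onto itself is denoted by $\Aut(K,k)$. We write $G'$ and $G^{(i)}$ for the derived subgroups of a group $G$, $s(G)$ for its derived length and $Z(G)$ for its center. The \emph{corank} of a subgroup of a finitely generated nilpotent group is the difference of the two Hirsch lengths. A number is \emph{$(a,b)$-bounded} if it is bounded by a function of $a$ and $b$.

\section{Nilpotent subgroups of the group $\Bir(X)$}

In the first two lemmas $k$ is finitely generated over $\QQ$, of transcendence degree $e$. By an \emph{arithmetic model} we mean an integral scheme with function field $K$ that is smooth and of finite type over a smooth $\ZZ$-algebra $R$ with $\Frac R=k$. A subgroup $S\subset\Aut(K/k)$ will be called \emph{analytic} if it preserves the local ring $(\mathcal O,\mathfrak m)$ of a closed point of an arithmetic model and acts trivially on $\mathcal O/\mathfrak m^3$. The latter ring is finite, so any group that preserves $\mathcal O$ has an analytic subgroup of finite index.

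Let $S$ be analytic, let $p$ be the characteristic of $\mathcal O/\mathfrak m$, and let $W$ be the ring of Witt vectors of this field. Write a regular system of parameters of $\mathcal O$ in the form
$$p,\ pt_1,\ldots,pt_e,\ px_1,\ldots,px_n\qquad (pt_i\in R).$$
Then $t$ is a transcendence basis of $k/\QQ$ and $x$ is one of $K/k$. The completion $W[[pt,px]]$ of $\mathcal O$ lies in the $p$-adic completion $\mathcal T=W\langle t,x\rangle$ of $W[t,x]$, and $\mathfrak m\subset p\mathcal T$. For $g\in S$ we have $g(x_i)-x_i\in p^2\mathcal T$. Hence $g$ extends to an automorphism of $\mathcal T$ over $W\langle t\rangle$ that is the identity modulo $p^2$. The logarithmic series converges and gives a derivation
\begin{equation}\label{log}
D_g=\log g\in\sum_{i=1}^n p^2\mathcal T\frac{\partial}{\partial x_i},\qquad g=\exp D_g .
\end{equation}
Two elements of $S$ commute if and only if their logarithms commute. The Campbell--Hausdorff series converges on derivations of the form (\ref{log}).

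\begin{lemma}\label{analytic}
Let $S$ be an analytic subgroup. Then:

{\rm 1.} If $S$ is nilpotent, then $s(S)\leq n$.

{\rm 2.} The center of $S$ is the centralizer in $S$ of at most $2n$ elements of $S$.
\end{lemma}

\begin{proof}
1. By the Campbell--Hausdorff formula,
$$[D_{g_1},\ldots,D_{g_c}]=\lim_{j\to\infty}p^{-jc}\log\,[g_1^{p^j},\ldots,g_c^{p^j}].$$
So the Lie algebra $L$ generated over $\QQ_p$ by all $D_g$ is nilpotent. It consists of derivations of the domain $\mathcal T[1/p]$ and has rank at most $n$ over $\Frac\mathcal T$. By \cite[Corollary 1]{MP} such an algebra satisfies $L^{(n)}=0$. The Campbell--Hausdorff formula shows, by induction on $i$, that $\log S^{(i)}$ lies in the $p$-adic closure of $L^{(i)}$. Thus $S^{(n)}=1$.

2. Among the $D_g$ choose a basis $D_1,\ldots,D_\rho$, $\rho\leq n$, of their span over $\Frac\mathcal T$. The common kernel $F\subset\Frac\mathcal T$ of these derivations is annihilated by every $D_g$. Let $C$ be the centralizer of $D_1,\ldots,D_\rho$ in $\sum_i(\Frac\mathcal T)\,\partial/\partial x_i$. If $\sum r_jE_j=0$ is a shortest relation between given elements $E_j\in C$, with $r_1=1$, then commutation with $D_i$ gives $D_i(r_j)=0$, so all $r_j$ lie in $F$. Therefore $\dim_FC\leq n$. The maps $\mathrm{ad}\,D_g$ are $F$-linear, so their common kernel on $C$ is the common kernel of at most $n$ of them. Together with $D_1,\ldots,D_\rho$ these give the required elements.
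\end{proof}

The next lemma uses partial actions on points over finite fields, as in \cite{Co1}.

\begin{lemma}\label{disc}
Every finitely generated torsion-free nilpotent subgroup $P\subset\Aut(K/k)$ contains an analytic subgroup of corank at most $n$.
\end{lemma}

\begin{proof}
Let $u_1,\ldots,u_h$ be a Mal'cev basis of $P$. Choose an affine arithmetic model with geometrically irreducible fibers over $R$, such that each $u_i$ induces an open immersion on an open set meeting every fiber. Fix a closed fiber $Y$ and a large finite extension $\mathbb F_q$ of its ground field. By the Lang--Weil estimate, $q^n/2\leq|Y(\mathbb F_q)|\leq 2q^n$, and each $u_i$ gives an injective map into $Y(\mathbb F_q)$ defined at all but $Cq^{n-1}$ points of $Y(\mathbb F_q)$, with $C$ independent of $q$.

Put $\varepsilon=1/(4hC)$. Each word $u_1^{j_1}\cdots u_h^{j_h}$ with $0\leq j_i\leq\varepsilon q$ is defined at no fewer than $q^n/4$ points. Hence there are points $\xi,\xi'\in Y(\mathbb F_q)$ such that at least $\varepsilon^hq^{h-n}/16$ of these words send $\xi$ to $\xi'$. All such words lie in one coset of the stabilizer $S\subset P$ of the local ring of the model at $\xi$.

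Let $h'$ be the Hirsch length of $S$. The elements $u\in gS$ satisfy the condition that $\log(g^{-1}u)$ belongs to the Lie algebra of the Mal'cev completion of $S$. In the coordinates $j_1,\ldots,j_h$ this condition defines a variety of dimension $h'$ whose degree is bounded in terms of $P$. So a coset contains $O(q^{h'})$ of our words, uniformly in $S$. For large $q$ we get $h'\geq h-n$. It remains to pass to a subgroup of finite index in $S$.
\end{proof}

The following fact is a simple case of Houghton's results on ends \cite{Ho}.

\begin{lemma}\label{ends}
Let a finitely generated nilpotent group $U$ act transitively on a set $O$. Suppose that $D\subset O$ is infinite, has infinite complement, and differs from each $gD$, $g\in U$, by a finite set. Then $U'$ has finite orbits on $O$.
\end{lemma}

\begin{proof}
Otherwise let $U_c$, $c\geq 2$, be the last term of the lower central series with infinite orbits. The group $U_{c+1}$ is finitely generated, so only finitely many of its orbits meet both $D$ and $O\setminus D$. Changing $D$ by a finite set and passing to the set of these orbits, we may assume that $U_{c+1}$ acts trivially. Then some $z\in U_c$ has an infinite orbit, and $z$ commutes with the action of $U$.

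Thus $U$ permutes the $z$-orbits transitively, and each of them is a copy of $\ZZ$. Each end of an orbit lies eventually in $D$ or eventually outside $D$, and this behavior at the two ends is the same for all orbits. Moreover, all but finitely many orbits lie entirely in $D$ or entirely outside $D$. If the two ends behave alike, then $D$ is finite or cofinite. If not, then there are finitely many orbits and $|zD\setminus D|\neq|D\setminus zD|$. This is also impossible, since $g\mapsto|gD\setminus D|-|D\setminus gD|$ is a homomorphism $U\to\ZZ$ and $z\in U'$.
\end{proof}

In the next proof we regularize an action one codimension at a time. This idea comes from \cite{LU}, \cite{Co2} and was applied to polycyclic groups in \cite{Go}. What we add is that an obstruction to regularization allows an induction on the dimension.

\begin{theorem}\label{nilp}
Every finitely generated nilpotent subgroup $U\subset\Bir(X)$ has a subgroup of finite index and of derived length at most $n=\dim X$.
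\end{theorem}

\begin{proof}
We use induction on $n$, the case of dimension zero being trivial, and assume that $k$ is finitely generated. Identify the points of $X$ with their local rings in $K$, and glue the translates $gX$, $g\in U$, along their common points. We obtain a smooth integral $k$-scheme $\mathfrak X$, possibly not separated, on which $U$ acts by automorphisms. Call a nonempty quasi-compact open subset $Y\subset\mathfrak X$ \emph{$j$-stable} if its set of points of codimension at most $j$ is $U$-invariant. The subset $X$ is $0$-stable.

Let $Y$ be $(j-1)$-stable, where $1\leq j\leq n$. Each closed subset $Y\setminus gY$ of $Y$ has codimension at least $j$, so it has finitely many points of codimension $j$. Call an orbit of points of codimension $j$ \emph{mixed} if it meets $Y$ but is not contained in $Y$. Since $U$ is finitely generated, there are finitely many mixed orbits. Let $O$ be one of them.

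\underline{Case 1.} The set $O\cap Y$ is not dense. The closure $\overline O$ in $\mathfrak X$ is then a proper invariant closed subset. So $Y\setminus\overline O$ is $(j-1)$-stable and has fewer mixed orbits.

\underline{Case 2.} The set $O\setminus Y$ is finite. Cover it by a finite union $V$ of translates of $Y$. The set $V\setminus Y$ has no points of codimension less than $j$ and finitely many of codimension $j$. Remove from $V$ the closures of those among the latter that are not in $O$. Then $Y\cup V$ is $(j-1)$-stable and has fewer mixed orbits.

\underline{Case 3.} The set $O\cap Y$ is dense and $O\setminus Y$ is infinite. By Lemma \ref{ends}, a subgroup of finite index in $U'$ fixes a point $\xi\in O$. It acts on the residue field $k(\xi)$, which has transcendence degree less than $n$. Pass to a subgroup of finite index that acts trivially on the algebraic closure of $k$ in $k(\xi)$, and apply the inductive assumption. We find a subgroup $S$ of finite index in $U'$ that fixes $\xi$ and is such that $S^{(n-1)}$ acts trivially on $k(\xi)$. Since $U'$ is finitely generated, we may take $S$ normal in $U$. Then $S^{(n-1)}$ fixes all points of $O$ and acts trivially on their residue fields. As $O\cap Y$ is dense, $S^{(n-1)}=1$. The finitely generated group $U/S$ has a finite commutator subgroup, so it is virtually abelian. The theorem holds in this case.

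If Case 3 never occurs, then after finitely many steps we reach a $U$-invariant $Y$. Spread out $Y$ and the generators of $U$ to an arithmetic model and its automorphisms. The model has finitely many closed points with a residue field of given order, so $U$ has an analytic subgroup of finite index. Now apply Lemma \ref{analytic}.
\end{proof}

\begin{corollary}\label{polyc}
Every virtually polycyclic subgroup of $\Bir(X)$ has a subgroup of finite index and of derived length at most $n+1$.
\end{corollary}

\begin{proof}
By Mal'cev's theorem there is a subgroup $G$ of finite index with $G'$ finitely generated and nilpotent. Theorem \ref{nilp} gives a characteristic subgroup $S$ of finite index in $G'$ with $s(S)\leq n$, and $G/S$ is virtually abelian.
\end{proof}

Both bounds are attained already by groups of automorphisms, see \cite{Ab} and \cite{Go}.

\section{Degrees and heights of birational transformations}

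Let $\mathcal P$ be the cone of finite formal sums $\sum c_i[\psi_i]$ with $\psi_i\in K$ and real $c_i\geq0$. By a \emph{Siu product of order $\nu$} we mean a symmetric multilinear function $\mathcal P^\nu\to\RR_{\geq0}$ that is invariant under $\Aut(K/k)$ and satisfies
\begin{equation}\label{siu}
(L^\nu)\,(M\cdot N_1\cdots N_{\nu-1})\leq\nu\,(M\cdot L^{\nu-1})\,(L\cdot N_1\cdots N_{\nu-1})
\end{equation}
for all $L,M,N_i\in\mathcal P$. Write $M\preceq L$ if $(M\cdot N_1\cdots N_{\nu-1})\leq(L\cdot N_1\cdots N_{\nu-1})$ for all $N_i\in\mathcal P$. This relation is transitive, compatible with sums and preserved by $\Aut(K/k)$.

\begin{lemma}\label{helly}
Let $L_0,\ldots,L_\nu\in\mathcal P$ satisfy $(L_j^\nu)>0$ for a Siu product of order $\nu$. Then $L_i\preceq\nu\sum_{j\neq i}L_j$ for some $i$.
\end{lemma}

\begin{proof}
Put $M_j=\sum_{s\neq j}L_s$ and choose $i$ with $(M_i^\nu)$ maximal. Every term in the expansion of $(L_i\cdot M_i^{\nu-1})$ omits some $L_j$ with $j\neq i$. The terms that omit $L_j$ have the sum $(L_i\cdot(M_j-L_i)^{\nu-1})\leq(M_j^\nu)/\nu$. Hence $(L_i\cdot M_i^{\nu-1})\leq(M_i^\nu)$, and (\ref{siu}) gives $L_i\preceq\nu M_i$.
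\end{proof}

The \emph{geometric product} $([\psi_1]\cdots[\psi_n])$ is the intersection number of the nef bundles $\psi_i^*\mathcal O(1)$ on any projective model on which the $\psi_i$ are morphisms to $\PP^1$. It equals $[K:k(\psi_1,\ldots,\psi_n)]$ if this degree is finite, and $0$ otherwise. It is invariant under $\Aut(K,k)$. Siu's theorem \cite[Theorem 2.2.15]{La} states that a difference $L-M$ of nef classes is big if $(L^n)>n(M\cdot L^{n-1})$. Therefore the geometric product is a Siu product of order $n$.

Fix a transcendence basis $x_1,\ldots,x_n$ of $K/k$, and for $g\in\Aut(K/k)$ put
$$H=[x_1]+\cdots+[x_n],\qquad\delta(g)=(gH\cdot H^{n-1}),\qquad c_H=n/(H^n).$$
By (\ref{siu}) we have $gH\preceq c_H\delta(g)H$, so the function $c_H\delta$ is submultiplicative. Hence the dynamical degree $\lambda(g)=\lim_j\delta(g^j)^{1/j}\geq1$ exists, and $c_H\delta(g^j)\geq\lambda(g)^j$ for $j\geq1$. A subgroup has \emph{zero entropy} if $\lambda=1$ on it.

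Fix also a projective embedding of $X$, and let $\deg\psi$ be the degree of the polar divisor of $\psi\in K$. Of two nef and big classes each is dominated by a multiple of the other. So $\deg\psi$ and $([\psi]\cdot H^{n-1})$ agree up to bounded factors. Consequently $\delta(g)$ is comparable with $\sum_i\deg(gx_i)$, the number $\lambda(g)$ does not depend on the choices made, and
\begin{equation}\label{compar}
\deg(\gamma\psi)\leq C_\gamma\deg\psi\qquad(\gamma\in\Aut(K,k),\ \psi\in K).
\end{equation}

Let $\mathcal C$ be the cone of all additive, positively homogeneous functions $u\colon\mathcal P\to\RR_{\geq0}$ that are monotone for the geometric relation $\preceq$. The group $\Aut(K,k)$ acts on $\mathcal C$. For a subgroup $U\subset\Aut(K/k)$ let $\Sigma(U)$ be the set of homomorphisms $\chi\colon U\to\RR_{>0}$ for which some nonzero $u\in\mathcal C$ satisfies $u\circ g=\chi(g)u$ for all $g\in U$. This set is permuted by the normalizer of $U$ in $\Aut(K,k)$. The next lemma is modeled on the theorem of Dinh and Sibony on commuting automorphisms \cite{DS}.

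\begin{lemma}\label{char}
Let $U$ be a subgroup of $\Aut(K/k)$. Then:

{\rm 1.} $|\Sigma(U)|\leq n$.

{\rm 2.} If $U$ is nilpotent of class at most $2$, then the subgroup $U_0=\bigcap_{\chi\in\Sigma(U)}\ker\chi$ has zero entropy.
\end{lemma}

\begin{proof}
1. Suppose that $\chi_0,\ldots,\chi_n\in\Sigma(U)$ are distinct, with eigenvectors $u_0,\ldots,u_n$. A lattice is not a finite union of hyperplane sections, so there is $g\in U$ for which the numbers $s_i=\log\chi_i(g)$ are distinct, say $s_0<\cdots<s_n$. Choose real $c_j$ with $c_j-c_{j+1}=(s_j+s_{j+1})/2$. Then $c_j+js_i<c_i+is_i$ for $j\neq i$. Apply Lemma \ref{helly} to $L_j=\exp(mc_j)\,g^jH$ and evaluate $u_i$ on the resulting inequality. Every element of $\mathcal P$ is dominated by a multiple of $H$, so $u_i(H)>0$, and we obtain
$$\exp m(c_i+is_i)\leq n\sum_{j\neq i}\exp m(c_j+js_i)$$
for some $i$. This is false for large $m$.

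2. The base $\{u\in\mathcal C\mid u(H)=1\}$ is convex and compact for pointwise convergence. By the Schauder--Tychonoff theorem, an automorphism has an eigenvector in every nonzero closed convex subcone that it preserves. If a group acts on such a subcone by commuting operators, then it has a common eigenvector there, because it acts by scalars on a minimal invariant subcone of the same kind.

Fix $g\in U$. For $z>\lambda(g)$ put $u_z(L)=\sum_{j\geq0}z^{-j}(g^jL\cdot H^{n-1})$. Then $u_z\in\mathcal C$,
$$u_z(gL)=z\bigl(u_z(L)-(L\cdot H^{n-1})\bigr),$$
and $u_z(H)\to\infty$ as $z\to\lambda(g)$. A limit point of $u_z/u_z(H)$ is an eigenvector of $g$ with eigenvalue $\lambda(g)$. Among such eigenvectors we can find a common eigenvector of $Z(U)$, with some character $\theta$.

The subcone $\mathcal C_\theta$ on which $Z(U)$ acts through $\theta$ is $U$-invariant. For $a\in U$ the abelian normal subgroup $\langle a,Z(U)\rangle$ has an eigenvector in $\mathcal C_\theta$, with some character $\chi$. The conjugates of $\chi$ by the powers of an element $b\in U$ take at $a$ the values $\chi(a)\theta([a,b])^j$, $j\in\ZZ$. By part 1, $\theta([a,b])=1$. So $U$ acts on $\mathcal C_\theta$ by commuting operators, and it has a common eigenvector in the subcone where $g$ acts by $\lambda(g)$. Thus $\lambda(g)$ is the value at $g$ of an element of $\Sigma(U)$.
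\end{proof}

For a group $A\simeq\ZZ^r$ we denote by $|a|$ the maximum norm with respect to a fixed basis.

\begin{lemma}\label{growth}
Consider a Siu product of order $\nu$, elements $L,N_i\in\mathcal P$ with $(L^\nu)>0$, and a subgroup $A\simeq\ZZ^r$ of $\Aut(K/k)$. Put $w(a)=(aL\cdot N_1\cdots N_{\nu-1})$. Suppose that $\limsup_{j\to\infty}w(ab^j)^{1/j}\leq1$ for all $a,b\in A$. Then $w(a)\leq C(1+|a|)^\kappa$, where $C$ is independent of $a$ and $\kappa$ depends only on $\nu$.
\end{lemma}

\begin{proof}
Fix $a,b\in A$ and put $Q=2\nu^2$. Apply Lemma \ref{helly} to $L_j=Q^{-j(j+1)}b^jL$, let $i$ be the resulting index, and translate the inequality by $ab^s$. In terms of $y_s=Q^{-(2i+1)s}w(ab^s)$ it gives
$$y_{s+i}\leq\nu\sum_{j\neq i}Q^{-(j-i)^2}y_{s+j}\leq\frac12\max_{j\geq0}y_j\qquad(s\geq0).$$
Since $y_s\to0$, the maximum exists, and if it is positive, then it is attained at an index less than $i$. Hence
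\begin{equation}\label{rec}
w(ab^\nu)\leq Q^{\nu(2\nu+1)}\max_{0\leq s<\nu}w(ab^s).
\end{equation}
Any element of norm at most $m$ can be written as $ab^\nu$ with $|a|<\nu$ and $|b|\leq m/\nu$. If $m\geq2\nu^2$ and $0\leq s<\nu$, then $|ab^s|\leq(1-\frac1{2\nu})m$. So the function $\mu(m)=\max_{|a|\leq m}w(a)$ satisfies $\mu(m)\leq Q^{\nu(2\nu+1)}\mu((1-\frac1{2\nu})m)$ for $m\geq2\nu^2$ by (\ref{rec}). The lemma follows by iteration.
\end{proof}

We recall the height on a finitely generated field, see \cite{Mo}, \cite{BPS}. A rational function field $\QQ(z)$ in several variables has a product formula with three kinds of places. These are the $p$-adic Gauss norms, the orders of vanishing along nonconstant irreducible polynomials in $\ZZ[z]$, weighted by their logarithmic Mahler measures, and the points of the unit torus, integrated with the Haar measure. Let $h$ be the associated absolute logarithmic height on the algebraic closure of $\QQ(z)$. It does not change when new variables are adjoined. If $P$ is a nonzero polynomial with integer coefficients and $\|P\|$ is the sum of their absolute values, then
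\begin{equation}\label{hpoly}
h(P(\alpha_1,\alpha_2,\ldots))\leq\log\|P\|+\sum_i(\deg_iP)\,h(\alpha_i).
\end{equation}
If $F/\QQ(z)$ is finite and $v$ is a valuation of $F$ that extends the $p$-adic Gauss valuation, with $v(p)=1$, then the product formula gives
\begin{equation}\label{liou}
v(\alpha)\log p\leq[F:\QQ(z)]\,h(\alpha)\qquad(0\neq\alpha\in F).
\end{equation}

\begin{proposition}\label{poly}
There is an integer $\kappa=\kappa(n)\geq1$ with the following property. Let $k$ be finitely generated over $\QQ$ with a transcendence basis $t_1,\ldots,t_e$, let $x_1,\ldots,x_n$ be a transcendence basis of $K/k$, and let $h$ be the height defined by $z=(t,x)$. If $A\simeq\ZZ^r$ is a subgroup of $\Aut(K/k)$ of zero entropy, then for some constant $C$
$$\deg(ax_i)+h(ax_i)\leq C(1+|a|)^\kappa\qquad(a\in A,\ 1\leq i\leq n).$$
\end{proposition}

\begin{proof}
For the degrees apply Lemma \ref{growth} to the geometric product and $w=\delta$.

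For the heights put $d=e+n+1$. Let $\overline{\mathcal O}(1)$ be the bundle $\mathcal O(1)$ on $\PP^1_\ZZ$ with the canonical metric, defined by the maximum norm. It is nef and has self-intersection zero. Interpret $[\psi]$ as $\psi^*\overline{\mathcal O}(1)$ on a projective model of $K$ over $\ZZ$. Arithmetic intersection numbers do not depend on the model and define an invariant product $\mathcal P^d\to\RR_{\geq0}$, which we write in braces. By Yuan's theorem \cite[Theorem 2.2]{Yu}, a difference $L-M$ of ample hermitian line bundles is big if $\{L^d\}>d\{M\cdot L^{d-1}\}$. This gives (\ref{siu}) with $\nu=d$ for ample bundles, and by continuity for nef ones. The projection formula gives the following standard identities (see \cite{Mo}, \cite{BPS}):

(a) a product that contains some $[t_i]$ twice is zero;

(b) $\{[2][\psi_1]\cdots[\psi_{d-1}]\}$ equals $[K:\QQ(\psi_1,\ldots,\psi_{d-1})]\log2$ if this degree is finite, and $0$ otherwise;

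(c) $\{[\psi][t_1]\cdots[t_e][x_1]\cdots[x_n]\}=[K:\QQ(t,x)]\,h(\psi)$.

\noindent In (b) the constant function $2$ gives the trivial bundle with a constant metric. In (c) both sides equal $[K:\QQ(t,x,\psi)]$ times the logarithmic Mahler measure of the irreducible integral polynomial relating $t,x,\psi$.

We have to remove the dependence of the order $d$ on $e$. Put
$$\langle L_0\cdots L_n\rangle=\{L_0\cdots L_n\cdot[t_1]\cdots[t_e]\},\qquad T=[t_1]+\cdots+[t_e].$$
Write (\ref{siu}) for the product in braces, with $L+sT$ in place of $L$ and with $[t_1],\ldots,[t_e]$ among the $N_i$. By (a) both sides are polynomials in $s$ of degree at most $e$. Compare the coefficients of $s^e$ and use the identity $d\binom{d-1}e=(n+1)\binom de$. We find that $\langle\ \rangle$ is a Siu product of order $n+1$. From now on $\preceq$ refers to this product.

By (b), $\langle[2]\cdot L_1\cdots L_n\rangle$ is a fixed positive multiple of the geometric product $(L_1\cdots L_n)$. Put $L=H+[2]$, so that $\langle L^{n+1}\rangle>0$. For $b\in A$ and $m\geq1$ we have
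$$\lim_{s\to\infty}(n+1)\frac{\langle b^mL\cdot(L+s[2])^n\rangle}{\langle(L+s[2])^{n+1}\rangle}=c_H\delta(b^m).$$
Put $\beta=c_H\delta(b^m)+1$. Then (\ref{siu}) gives $b^mL\preceq\beta(L+s[2])$ for some $s$. Since $[2]$ is invariant, $b^{mj}L\preceq\beta^j(L+js[2])$ for all $j\geq0$. As $\lambda(b)=1$, we have $\beta^{1/m}\to1$ when $m\to\infty$. So the function $w(a)=\langle aL\cdot[x_1]\cdots[x_n]\rangle$ satisfies the conditions of Lemma \ref{growth} with $\nu=n+1$. Finally, $w(a)\geq\sum_ih(ax_i)$ by (c).
\end{proof}

\section{Abelian subgroups of zero entropy}

For an element $g$ and a subgroup $B$ of $\Aut(K/k)$ put
$$K_g=\{\psi\in K\mid\sup_{j\in\ZZ}\deg(g^j\psi)<\infty\},\qquad K_B=\bigcap_{g\in B}K_g.$$
We call $g$ \emph{bounded} if $K_g=K$. The field of invariants of $B$ is denoted by $K^B$.

\begin{lemma}\label{fields}
{\rm 1.} The set $K_B$ is a subfield that contains $k$ and is algebraically closed in $K$. For $\gamma\in\Aut(K,k)$ we have $\gamma K_B=K_{\gamma B\gamma^{-1}}$. An element $g$ is bounded if and only if $\sup_{j\in\ZZ}\delta(g^j)<\infty$.

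{\rm 2.} Let $k'$ be an extension of $k$ and $K'=\Frac(K\otimes_kk')$. If $K'_B\neq k'$, then $K_B\neq k$.
\end{lemma}

\begin{proof}
1. We have $\deg\psi^{-1}=\deg\psi$. The polar divisor of a sum, of a product, or of a root of a monic polynomial is at most the sum of the polar divisors of the summands, factors or coefficients. This proves the first statement. The second follows from (\ref{compar}), and the third from the first applied to $x_1,\ldots,x_n$.

2. Take $\Psi\in K'_B\setminus k'$. We may assume that $k'$ is the function field of a smooth integral $k$-scheme $S$. For a general closed point $s\in S$ the function $\Psi$ is regular at the generic point of $X\times s$ and has a nonconstant restriction $\psi$ to $X\times s$. For every $g\in B$ the function $g\Psi$ is then regular at this point as well, and restricts to $g\psi$. Restricting its polar divisor we get $\deg(g\psi)\leq\deg(g\Psi)$. So we may assume that $k'/k$ is a finite Galois extension. Then the conjugates of $\Psi$ over $K$ lie in $K'_B$. Their elementary symmetric functions lie in $K_B$ and are not all constant.
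\end{proof}

\begin{proposition}\label{key}
There is a number $r_0=r_0(n)$ such that every subgroup $A\simeq\ZZ^r$ of $\Aut(K/k)$ of zero entropy contains a subgroup $B$ of corank at most $r_0$ with $K_B\neq k$.
\end{proposition}

\begin{proof}
Put $l=2n$ and $r_0=n+l(l+1)\kappa$, where $\kappa$ is taken from Proposition \ref{poly}. Assume that $k$ is finitely generated. By Lemma \ref{disc} it suffices to treat a nontrivial analytic group $A$ and to find $B$ of corank at most $l(l+1)\kappa$. We use the coordinates $t,x$ of Section 1.

Let $A$ act diagonally on the function field $F$ of $X\times X$, and let $y_1,\ldots,y_n$ be the copies of $x_1,\ldots,x_n$ on the second factor. Completing the square of the arithmetic model over $R$ at the diagonal point, we embed $F$ into $\Frac W\langle t,x,y\rangle$. Let $v$ be the Gauss valuation of this field. An element $a\in A$ acts on $W\langle t,x,y\rangle$ as $\exp E_a$, where $E_a=D_a^{x}+D_a^{y}$ is the sum of the two copies of the derivation (\ref{log}).

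\underline{Step 1.} \emph{The rank $\rho$ of the family $E_a$ over $\Frac W\langle t,x,y\rangle$ is less than $l$.}
When commuting derivations are expanded in a basis chosen among them, the coefficients are annihilated by all of them, as one sees by taking commutators (cf. \cite[Lemma 3]{MP}). If the $D_a$ have rank less than $n$, then $\rho\leq2n-2$. If they have rank $n$, then their coefficients in such a basis are annihilated by all $\partial/\partial x_i$, so they lie in $\Frac W\langle t\rangle$. The coefficients are then the same for both copies, and $\rho=n$.

\underline{Step 2.} \emph{Let $m$ be a large integer, $Q=m^{l\kappa}$ and $M=Q^l$. Let $\varphi_1,\ldots,\varphi_M$ be the monomials in $x,y$ of degree less than $Q$ in each variable. After replacing $A$ by a subgroup of finite index, independent of $m$, there are $f_1,\ldots,f_M\in F$, not all zero, such that}
\begin{equation}\label{aux}
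\sum_{j=1}^Mf_j\cdot a(\varphi_j)=0\qquad\mbox{\emph{for all} }|a|\leq lm.
\end{equation}
Choose a basis $E_1,\ldots,E_\rho$ among the $E_a$ and write $E_a=\sum c_i(a)E_i$. The coefficients $c_i(a)$ are annihilated by all $E_j$ and are additive in $a$. Keeping the $E_i$ and replacing $A$ by $A^{p^s}$ for a large $s$, we achieve $v(c_i(a))\geq0$ for all $a$. In multi-index notation,
$$a(\varphi_j)=\sum_{\alpha\in\mathbb N^\rho}c(a)^\alpha\,\frac{E^\alpha\varphi_j}{\alpha!},\qquad v\Bigl(\frac{E^\alpha\varphi_j}{\alpha!}\Bigr)\geq\alpha_1+\cdots+\alpha_\rho,$$
because each $E_i$ is divisible by $p^2$.

Take any $a_1,\ldots,a_M$ of norm at most $lm$, and expand $\Delta=\det(a_i(\varphi_j))$ by multilinearity in the rows. Only the terms with $M$ distinct multi-indices $\alpha$ survive. At most $M/2$ multi-indices have the sum of their entries less than $(M/2)^{1/\rho}-1$. Since $\rho\leq l-1$, for large $m$ we get
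$$v(\Delta)\geq C_1M^{1+1/\rho}\geq C_1MQ\,m^{\kappa l/(l-1)}.$$
Here and below $C_1,C_2,\ldots$ are positive constants independent of $m$ and of the $a_i$. On the other hand, $\Delta$ is an integral polynomial $P$ in the $lM$ elements $a_i(x_s),a_i(y_s)$, of degree less than $Q$ in each of them and with $\|P\|\leq M!$. For the height defined by $(t,x,y)$, inequality (\ref{hpoly}) and Proposition \ref{poly} give
$$h(\Delta)\leq\log M!+C_2MQ\,m^\kappa\leq C_3MQ\,m^\kappa.$$
By (\ref{liou}), $\Delta=0$ for large $m$. So the matrix $(a(\varphi_j))$, $|a|\leq lm$, has rank less than $M$ over $F$, which proves (\ref{aux}).

\underline{Step 3.} \emph{Let $A$ act on $F\otimes_kF$ through the first factor. Then a subgroup $B$ of corank at most $l(l+1)\kappa$ preserves a nonzero prime ideal of $F\otimes_kF$.}
The scheme $Y^\circ=\Spec(F\otimes_kF)$ is a localization of the $l$-dimensional smooth projective variety $Y=(X\times X)\otimes_kF$ over the second copy of $F$. By the dimension of a closed subset of $Y^\circ$ we mean the dimension of its closure in $Y$. It is preserved by $A$, since it is computed from the transcendence degrees of residue fields over $F$.

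Put $f=\sum\varphi_j\otimes f_j\neq0$. For $0\leq j\leq l$ let $V_j\subset Y^\circ$ be the set of common zeros of the functions $af$ with $|a|\leq jm$. By (\ref{aux}) all these functions lie in the kernel of the multiplication map $F\otimes_kF\to F$. Hence
$$l-1\geq\dim V_0\geq\dim V_1\geq\cdots\geq\dim V_l\geq0,$$
and $\dim V_j=\dim V_{j+1}$ for some $j$. Let $Z$ be a component of $V_{j+1}$ of this dimension and $B$ be its stabilizer in $A$. For $|a|\leq m$ the set $aZ$ lies in $V_j$ and is therefore a component of $V_j$. If $B$ has corank $c$, we obtain in this way at least $m^c$ distinct components.

For $|a|\leq lm$ the polar divisor of $af$ on $Y$ is at most $Q$ times the sum of the polar divisors of the $a(x_s),a(y_s)$. By Proposition \ref{poly} the zero divisor of $af$ has degree at most $Q_1=C_4m^{(l+1)\kappa}$. So its support is cut out set-theoretically by forms of degree at most $Q_1$. By B\'ezout's inequality \cite[Proposition 2.3]{HeS}, any family of such forms cuts out on $Y$ a set with at most $Q_1^l\deg Y$ irreducible components. Hence $m^c\leq C_5m^{l(l+1)\kappa}$, and $c\leq l(l+1)\kappa$ if $m$ is large. The ideal of $Z$ is $B$-invariant and contains $f$.

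\underline{Step 4.} \emph{We have $K_B\neq k$.}
In the ideal just found take a nonzero element $\sum\psi_i\otimes\eta_i$ with the least number of terms, normalized by $\psi_1=1$. The $\eta_i$ are linearly independent over $k$. Subtracting from this element its image under $b\in B$ we get a shorter one, so all $\psi_i$ are $B$-invariant. They are not all in $k$, since otherwise the element would be a unit. Thus there is $\Psi\in F^B\setminus k$.

By symmetry we may assume that $\Psi$ does not lie in the function field $k'$ of the second factor of $X\times X$. Regard $F$ as the function field of $X\otimes_kk'$. For $b\in B$ we have $(b\otimes1)\Psi=(1\otimes b^{-1})\Psi$. The right side is obtained from $\Psi$ by an automorphism of the ground field $k'$, so it has the same degree as $\Psi$. Now Lemma \ref{fields} gives $K_B\neq k$.
\end{proof}

A subgroup $\Gamma\subset\Aut(K,k)$ will be called \emph{primitive} if it preserves no intermediate field $E$ with $0<\trdeg(E/k)<n$.

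\begin{proposition}\label{rank}
Let $A\subset\Aut(K/k)$ be a torsion-free abelian group of zero entropy that is normalized by a primitive group $\Gamma$ and has no bounded elements except $1$. Then the rank of $A$ is at most $2^nr_0(n)$. If $n=2$, then $A=1$.
\end{proposition}

\begin{proof}
For a finitely generated subgroup $V\subset A$ let $\tau_V(j)$ be the maximum of $\trdeg(K_B/k)$ over all subgroups $B\subset V$ of corank at most $j$. It does not decrease when $j$ grows and does not increase when $V$ grows. Choose $V_0$ such that the numbers $\tau(2^ir_0)=\tau_V(2^ir_0)$, $0\leq i\leq n$, are the same for all $V\supset V_0$. By Proposition \ref{key} these $n+1$ numbers lie between $1$ and $n$. Hence $\tau(j)=\tau(2j)$ for some $j=2^ir_0$ with $i<n$.

Call $B$ \emph{extremal} if it has corank at most $j$ in some $V\supset V_0$ and $\trdeg(K_B/k)=\tau(j)$. If $B_1$ and $B_2$ are extremal, then $B=B_1\cap B_2\cap V_0$ has corank at most $2j$ in $V_0$. The field $K_B$ contains $K_{B_1}$ and $K_{B_2}$ and has transcendence degree at most $\tau(j)$. These fields are algebraically closed in $K$, so they coincide. Thus all extremal subgroups give the same field $E$.

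For $\gamma\in\Gamma$ choose $V$ such that both $V$ and $\gamma V\gamma^{-1}$ contain $V_0$. Conjugating an extremal subgroup of corank at most $j$ in $V$ we get an extremal subgroup again, so $\gamma E=E$. By primitivity $E=K$. Extremal subgroups therefore consist of bounded elements and are trivial. Hence every $V\supset V_0$ has rank at most $j$.

Let $n=2$ and $1\neq a\in A$. A birational transformation of a complex projective surface with $\lambda=1$ and unbounded degrees preserves a fibration over a curve, by the theorem of Gizatullin and Diller--Favre \cite[Theorem 0.2]{DF}. If a transformation preserves a fibration over a curve, then it preserves the degrees of all functions coming from this curve. Descending to a finitely generated field, embedding it in $\CC$ and using Lemma \ref{fields}, we get $K_a\neq k$. So $K_a$ is the function field of a curve. It is preserved by $A$, whence $K_A=K_a$. Since $K_A$ is $\Gamma$-invariant, this contradicts primitivity.
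\end{proof}

\section{Solvable subgroups of $\Bir(X)$}

\begin{remark}\label{quoted}
We will use the following known theorems.

(a) A virtually solvable subgroup of $\GL_d$ over an algebraically closed field of characteristic zero has a normal triangularizable subgroup of $d$-bounded index (Mal'cev and Platonov, see \cite[Chapters 3 and 10]{Weh}).

(b) A group with a subgroup of finite index $i$ and derived length at most $d$ has a characteristic subgroup of $(i,d)$-bounded index and derived length at most $d$ \cite{KM}.

(c) The finite subgroups of $\Bir(X)$ have bounded order if $k$ is finitely generated over $\QQ$, and also if $X$ is not uniruled and $H^1(X,\mathcal O_X)=0$ \cite[Theorems 1.4 and 1.8]{PS1}.

(d) There is $J(n)$ such that, for rationally connected $X$ of dimension at most $n$, every finite subgroup of $\Bir(X)$ has an abelian subgroup of index at most $J(n)$ \cite[Theorem 1.8]{PS2}.

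The boundedness of Fano varieties assumed in \cite{PS1}, \cite{PS2} was proved in \cite{Bi}. Rational connectedness and uniruledness are understood over the algebraic closure $\bar k$.
\end{remark}

Passing to a subgroup of finite index in a normal subgroup may cost one unit of derived length, as in the next lemma. We will have to keep track of this cost.

\begin{lemma}\label{central}
Let $N$ be a normal subgroup of a group $\Gamma$. If $N$ has a subgroup of index at most $i$ and derived length at most $d$, then $\Gamma$ has a normal subgroup $\Gamma_0$ of $(i,d)$-bounded index with $s(N\cap\Gamma_0)\leq d+1$.
\end{lemma}

\begin{proof}
Take a characteristic subgroup $N_1\subset N$ as in Remark \ref{quoted}(b), and let $\Gamma_0$ be the centralizer of the finite group $N/N_1$ in $\Gamma$.
\end{proof}

In Lemmas \ref{affine}, \ref{rc} and Proposition \ref{prim}, $\Gamma$ is a virtually solvable subgroup of $\Aut(K,k)$ and $N=\Gamma\cap\Aut(K/k)$. We say that $N$ is \emph{affine} if $X_{\bar k}$ is birational to a connected commutative algebraic group $G$ in such a way that $N\subset G(\bar k)\rtimes\Aut(G)$.

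\begin{lemma}\label{affine}
{\rm 1.} If $N$ is affine, then $\Gamma$ has a normal subgroup $\Gamma_0$ of $n$-bounded index with $s(N\cap\Gamma_0)\leq2n$.

{\rm 2.} Suppose that $\Gamma$ is primitive and normalizes a torsion-free abelian subgroup $A\subset N$ containing a bounded element other than $1$. Then $N$ is affine.
\end{lemma}

\begin{proof}
1. The action on the Lie algebra embeds $\Aut(G)$ into $\GL_n(\bar k)$. If $n=1$, then $s(N)\leq2$. If $n\geq2$, then by Remark \ref{quoted}(a) the group $N$ has a subgroup of $n$-bounded index and derived length at most $n+1$. Lemma \ref{central} gives the bound $n+2\leq2n$.

2. Since $c_H\delta$ is submultiplicative, the bounded elements of $A$ form a subgroup, and it is normal in $\Gamma$. So we may assume that all elements of $A$ are bounded. As $B$ runs over the finitely generated subgroups of $A$, the algebraic closures of the fields $K^B$ in $K$ have a smallest member. It is $\Gamma$-invariant, and it differs from $K$ because $A$ has an element of infinite order. Hence $K^B=k$ for some $B$, and then $B$ has no nonconstant invariants over $\bar k$ either.

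The function $\delta$ is bounded on $B$. By Weil's regularization theorem (\cite{We}, see also \cite[Section 2]{Ca}), a group of bounded degree is a dense subgroup of an algebraic group that acts faithfully and regularly on some model over $\bar k$. The identity component $G$ of this group is commutative and has no nonconstant invariants. By Rosenlicht's theorem it has a dense orbit, on which it must act simply transitively. Identify this orbit with $G$.

If a birational map $g$ of $G$ commutes with a dense group of translations, then $x\mapsto g(x)-x$ is constant, so $g$ is a translation. Applying this to $B\cap G$, we see that $A$ is a dense subgroup of $G(\bar k)$ and that $G(\bar k)$ is the centralizer of $A$ in $\Bir(G)$. Thus $N$ normalizes $G(\bar k)$. The domain of definition of any $g\in N$ is then invariant under translations, so $g$ is biregular. After composition with a translation it fixes $0$ and is a group automorphism.
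\end{proof}

\begin{proposition}\label{prim}
Let $\Gamma$ be primitive. Suppose that every locally finite subgroup of $N$ is finite and has an abelian subgroup of index at most $J$. Then $\Gamma$ has a normal subgroup $\Gamma_0$ of $(n,J)$-bounded index with $s(N\cap\Gamma_0)\leq2n$.
\end{proposition}

\begin{proof}
The product $\Phi$ of all finite normal subgroups of $N$ is locally finite, hence finite, and it is normal in $\Gamma$. By Lemma \ref{central} there is a normal subgroup $\Gamma_1\subset\Gamma$ of $J$-bounded index with
\begin{equation}\label{phi}
s(\Phi\cap\Gamma_1)\leq2.
\end{equation}

Let $n=1$. If $N$ is finite, then (\ref{phi}) is the assertion. Otherwise $N$ is metabelian. Indeed, over $\bar k$ it either acts on an elliptic curve, or lies in a Borel subgroup or in the normalizer of a torus of $\mathrm{PGL}_2$.

Let $n\geq2$. The group $\overline\Gamma=\Gamma/\Phi$ acts faithfully and primitively on $K^\Phi$. Its normal subgroup $G=N/\Phi\subset\Aut(K^\Phi/k)$ has no nontrivial locally finite normal subgroups. In particular, its nilpotent normal subgroups are torsion-free. Let $U\subset G$ be maximal among the subgroups that are normal in $\overline\Gamma$ and nilpotent of class at most $2$. We claim that the centralizer $C=C_G(U)$ satisfies
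\begin{equation}\label{self}
C_G(U)=Z(U).
\end{equation}
If $B/Z(U)$ is an abelian subgroup of $C/Z(U)$ normalized by $\overline\Gamma$, then $UB$ has class at most $2$, so $B=Z(U)$. The virtually solvable group $C/Z(U)$ therefore has trivial solvable radical and is finite. By Schur's theorem $C'$ is finite, hence trivial. Taking $B=C$ we get (\ref{self}).

Apply Lemma \ref{char} to the action of $U$ on $K^\Phi$. It gives a subgroup $U_0\subset U$ of zero entropy, normal in $\overline\Gamma$. The kernel of the action of $\overline\Gamma$ on $\Sigma(U)$ has index at most $n!$ and acts trivially on $U/U_0$. Put $Z_0=Z(U_0)$.

\underline{Case 1.} The group $Z_0$ contains a bounded element other than $1$. Let $A$ be the preimage of $Z_0$ in $N$ and $A_1=C_A(\Phi)$. Then $A_1$ has finite index in $A$, and $A_1'\subset A_1\cap\Phi\subset Z(A_1)$. So the $|\Phi|$-th powers of elements of $A_1$ are central in $A_1$. The torsion of $Z(A_1)$ lies in $\Phi$. Hence $Z(A_1)^{|\Phi|}$ is a torsion-free abelian normal subgroup of $\Gamma$ that contains a positive power of every element of $A$. An element of $A$ that is bounded on $K^\Phi$ is bounded on $K$, as one sees by choosing the transcendence basis in $K^\Phi$. Now Lemma \ref{affine} completes the proof.

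\underline{Case 2.} The group $Z_0$ has no bounded elements except $1$. If $n=2$, then $Z_0=1$ by Proposition \ref{rank}, so $U_0=1$. A normal subgroup of index at most $2$ in $\overline\Gamma$ then centralizes $U$, and by (\ref{self}) it meets $G$ in an abelian group. Together with (\ref{phi}) this gives the bound $3$.

Assume that $n\geq3$. By Proposition \ref{rank} the rank $\zeta$ of $Z_0$ is $n$-bounded. The group $U_0/Z_0$ is torsion-free abelian. On $V=(U_0/Z_0)\otimes\QQ$ the commutator defines an alternating form with values in $\QQ^\zeta$ and with zero radical. Let us show that
\begin{equation}\label{dimV}
\dim V\leq n+3n\zeta.
\end{equation}
Any finite dimensional subspace $V_1\subset V$ is spanned by a finitely generated subgroup $P\subset U_0$. By Lemma \ref{disc}, $P$ has an analytic subgroup whose span $V_2$ has codimension at most $n$ in $V_1$. By part 2 of Lemma \ref{analytic} the radical of the form on $V_2$ has codimension at most $2n\zeta$ in $V_2$. Orthogonality to a complement of $V_2$ in $V_1$ imposes at most $n\zeta$ further conditions. So the radical of the form on $V_1$ has codimension at most $n+3n\zeta$ in $V_1$. Any given finite dimensional subspace of $V$ meets this radical trivially when $V_1$ is large enough, and (\ref{dimV}) follows.

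Apply Remark \ref{quoted}(a) to the representation of $\overline\Gamma$ on $(Z_0\oplus V)\otimes\CC$. We get a normal subgroup $\Gamma_2\subset\overline\Gamma$ of $n$-bounded index that is triangularizable on this space and acts trivially on $U/U_0$. Put $G_1=(G\cap\Gamma_2)'$. This group acts unipotently on the torsion-free groups $Z_0$ and $U_0/Z_0$, so $[U,G_1,\ldots,G_1]=1$ for a sufficiently long commutator. The stability group of a finite series of subgroups is nilpotent, by the theorem of Kaloujnine and Hall. Hence $G_1/C_{G_1}(U)$ is nilpotent. Since $C_{G_1}(U)\subset U$ by (\ref{self}), the group $G_1$ is nilpotent, and therefore torsion-free.

In a finitely generated torsion-free nilpotent group all subgroups of finite index have the same derived length, since they have the same Mal'cev completion. Applying Theorem \ref{nilp} to the finitely generated subgroups of $G_1$, we get $s(G_1)\leq n$ and $s(G\cap\Gamma_2)\leq n+1$. Let $\Gamma_0$ be the intersection of $\Gamma_1$ with the preimage of $\Gamma_2$. By (\ref{phi}),
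$$s(N\cap\Gamma_0)\leq2+(n+1)\leq2n.\qedhere$$
\end{proof}

\begin{remark}\label{tower}
For any $\Gamma\subset\Aut(K,k)$ choose a maximal chain $k=K_0\subset K_1\subset\cdots\subset K_m=K$ of $\Gamma$-invariant subfields that are algebraically closed in $K$. Let $\Gamma_i$ be the image of $\Gamma$ in $\Aut(K_i,K_{i-1})$, and put $N_i=\Gamma_i\cap\Aut(K_i/K_{i-1})$ and $n_i=\trdeg(K_i/K_{i-1})$. Each $\Gamma_i$ is primitive. Suppose that each $\Gamma_i$ has a normal subgroup of finite index whose intersection with $N_i$ has derived length at most $2n_i$, and let $\Gamma_0\subset\Gamma$ be the intersection of their preimages. Filtering $\Gamma_0\cap\Aut(K/k)$ by the kernels of its actions on the $K_i$, we see that its derived length is at most $\sum2n_i=2n$.
\end{remark}

\begin{lemma}\label{rc}
There is a number $I(n)$ with the following property. Let $X$ be rationally connected, and let $\Gamma$ act trivially on a subfield over which $k$ is finitely generated. Then $\Gamma$ has a normal subgroup $\Gamma_0$ of index at most $I(n)$ with $s(N\cap\Gamma_0)\leq2n$.
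\end{lemma}

\begin{proof}
Let first $\Gamma$ be finitely generated. The extension $K/k$ and the generators of $\Gamma$ are given by finitely many coefficients from the fixed subfield. So we may assume that $k$ is finitely generated over $\QQ$. Take a chain as in Remark \ref{tower}. Each $K_i/k$ is the function field of a rationally connected variety, since it is dominated by $X$, and $N_i\subset\Aut(K_i/k)$. By Remark \ref{quoted}(c),(d), Proposition \ref{prim} applies to every $\Gamma_i$ with $J=J(n)$. This gives $\Gamma_0$ of index at most some $I(n)$.

In general, for a finitely generated subgroup $\Lambda\subset\Gamma$ consider the set of normal subgroups $\Lambda_0\subset\Lambda$ of index at most $I(n)$ with $s(N\cap\Lambda_0)\leq2n$. These sets are finite and nonempty, and they form an inverse system under intersection. Its limit is nonempty, and the union of a compatible family is the required subgroup.
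\end{proof}

\begin{theorem}\label{main}
Let $X$ be a geometrically integral variety of dimension $n$ over a field of characteristic zero and $\Gamma$ be a virtually solvable subgroup of $\Bir(X)$. Then $\Gamma$ has a normal subgroup $\Gamma_0$ of finite index with $s(\Gamma_0)\leq2n$. If a smooth projective model of $X$ is rationally connected, then $\Gamma_0$ can be chosen of index at most $I(n)$, a number depending only on $n$.
\end{theorem}

\begin{proof}
The second statement is Lemma \ref{rc} with $N=\Gamma$. For the first one, take a chain as in Remark \ref{tower} and fix $i$. We need a normal subgroup of finite index in $\Gamma_i$ that meets $N_i$ in a group of derived length at most $2n_i$. Let $Y$ be a smooth projective model of $K_i/K_{i-1}$. The maximal rationally connected fibration, the Albanese map and the Iitaka fibration of $Y$ are canonical, so they define $\Gamma_i$-invariant subfields of $K_i$. By primitivity each of these maps is constant or generically finite onto its image.

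If $Y$ is uniruled, then it is rationally connected, and Lemma \ref{rc} applies to $\Gamma_i$. If $Y$ is not uniruled and $H^1(Y,\mathcal O_Y)=0$, then the finite subgroups of $N_i$ have bounded order by Remark \ref{quoted}(c), and Proposition \ref{prim} applies.

In the remaining case the Albanese map is generically finite onto its image. The Kodaira dimension of $Y$ is then nonnegative, so it equals $n_i$ or $0$. If it equals $n_i$, then $N_i$ is finite and Proposition \ref{prim} applies again. If it equals $0$, then the Albanese map is surjective with connected fibers by Kawamata's theorem \cite[Theorem 1]{Ka}. So $Y$ is geometrically birational to an abelian variety, $N_i$ is affine, and Lemma \ref{affine} applies.
\end{proof}

\begin{corollary}\label{zass}
Let $k$ be a field of characteristic zero and $\mathcal G$ be one of the following groups: {\rm(1)} the Cremona group $\Cr_n(k)$; {\rm(2)} the automorphism group of the $k$-algebra $k[x_1,\ldots,x_n]$; {\rm(3)} the group $\Bir(X)$ of a rationally connected variety of dimension $n$. Then every solvable subgroup of $\mathcal G$ has derived length at most $2n+\log_2I(n)$.
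\end{corollary}

A bound for the derived length can be checked on finitely generated subgroups. Together with Zorn's lemma this gives the next statement.

\begin{corollary}
Let $\mathcal G$ be as in Corollary \ref{zass}. Then every locally solvable subgroup of $\mathcal G$ is solvable, every solvable subgroup lies in a maximal solvable subgroup, and every subgroup of $\mathcal G$ has a largest solvable normal subgroup.
\end{corollary}

The triangular group is the counterpart of the extremal Lie algebra in \cite{MP}, \cite{MR}. It shows that $2n$ is the best constant in Theorem \ref{main} (compare \cite{RUS}).

\begin{example}\label{sharp}
Let $T_n\subset\Cr_n(k)$ consist of all maps $x_i\mapsto a_ix_i+b_i$ with $a_i,b_i\in k(x_1,\ldots,x_{i-1})$ and $a_i\neq0$. Then $T_n=(F\rtimes F^*)\rtimes T_{n-1}$, where $F=k(x_1,\ldots,x_{n-1})$, so $T_n$ is solvable. Let $\Delta$ be a normal subgroup of finite index $m$ in $T_n$. We show by induction that $\Delta^{(2n-1)}$ contains the group $F$ of translations of $x_n$.

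The group $\Delta$ contains $F$ and $(F^*)^m$. If $n>1$, then $\Delta^{(2n-3)}$ contains the map $g\colon x_{n-1}\mapsto x_{n-1}+1$ by the inductive assumption. The $(2n-2)$-fold commutator of $x_{n-1}^m\in F^*$ with $g$ is an element $a\in F^*\cap\Delta^{(2n-2)}$. It has a zero or a pole along $x_{n-1}=0$, so $a\neq1$. For $n=1$ take $a=2^m$. Since $[a,F]=F$, we get successively $F\subset\Delta^{(j)}$ for $j=1,\ldots,2n-1$. Thus no subgroup of finite index in $T_n$ has derived length less than $2n$.
\end{example}

\end{document}
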